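\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{maintheorem}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\free}[1]{\mathsf{Free}(#1)}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\EG}{\mathfrak{G}}
\DeclareMathOperator{\maj}{maj}
\renewcommand{\paragraph}[1]{\smallskip\noindent\textit{#1}}

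\begin{document}

\title[Polynomial-time isomorphism or subdivisions of every graph]{Hereditary classes of graphs: polynomial-time isomorphism or subdivisions of every graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 05C60, 68Q25; Secondary 03C13, 05C75}
\keywords{Forbidden induced subgraphs, graph isomorphism, interpretations, flips, VC dimension}

\begin{abstract}
We study the isomorphism problem for the class $\free\S$ of finite graphs that omit an arbitrary, possibly infinite, collection $\S$ of induced subgraphs. We prove that either this problem is solvable in polynomial time, or $\free\S$ encodes every finite graph by subdividing its edges. The encoding takes one of three explicit forms, and it appears once the nearly complete pairs of an equitable partition are complemented. Thus, unless graph isomorphism is in $\mathsf P$, no hereditary class is GI-complete without containing such encodings. This answers a question of Cipriani, Fokina, Harrison-Trainor, Ko and Rossegger, for interpretations by subdivision. The theorem is an induced, dense version of the Grohe--Marx theorem on excluded topological minors. It contains both that theorem and the Grohe--Schweitzer theorem on bounded rank-width.
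\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every hereditary class of finite graphs has the form
\[\free\S=\{\G:\G\text{ is a finite graph with no induced subgraph in }\S\}\]
for some collection $\S$. There is a standard way to show that isomorphism on such a class is as hard as graph isomorphism in general (GI-complete). One subdivides the edges of an arbitrary graph, perhaps passes to the line graph, and complements the edges between certain sets of vertices. Bipartite, split and co-bipartite graphs are handled in this way, and Schweitzer~\cite{Schweitzer} made the method systematic. For the resulting classifications with one or two forbidden graphs, see \cite{BoothColbourn,Schweitzer,Bonamy}.

Cipriani, Fokina, Harrison-Trainor, Ko and Rossegger~\cite{source} found that countable graphs can be hard for a different reason. Countable cographs have an isomorphism problem of maximal complexity, although they admit decomposition trees and are not on top for bi-interpretability. Their Question~1.1 asks whether this can happen for finite graphs: is there an $\S$ for which $\free\S$ is GI-complete and yet does not interpret arbitrary graphs? We show, with no assumption on $\S$, that a class which does not encode every graph by subdivision has a polynomial-time isomorphism test. Two definitions make this precise.

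\begin{definition}
Let $N[x]$ denote the closed neighborhood of $x$. A partition $\PP$ of the vertices of a graph is \define{equitable} if for all classes $C,D$ the number $|N[x]\cap D|/|D|$ is the same for all $x\in C$. This number is the \define{density} of $(C,D)$. The \define{flip} $F_\PP$ is obtained by complementing the edges in every pair of classes, possibly equal, of density greater than $1/2$. The flip is \define{$h$-sparse} if every density is at most $1/h$ or at least $1-1/h$, and every class has either one or at least $h$ vertices.
\end{definition}

\begin{definition}
Let $h\ge4$. Take a subdivision of $K_h$ in which every edge is subdivided at least once. An \define{$h$-web} is such a graph, or its line graph, or such a graph with its $h$ branch vertices made pairwise adjacent. A graph is \define{$h$-tame} if none of its induced subgraphs has an $h$-sparse flip containing an induced $h$-web.
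\end{definition}

Deleting paths from an $h$-web leaves a subdivision, in the corresponding form, of any prescribed graph on $h$ vertices.

\begin{maintheorem}
For every $h$, isomorphism of $h$-tame graphs is decidable in polynomial time. Hence every collection $\S$ of finite graphs satisfies at least one of the following:
\begin{enumerate}
\item[(i)] isomorphism on $\free\S$ is in $\mathsf P$;
\item[(ii)] for every $h$, some graph in $\free\S$ has an $h$-sparse flip containing an induced $h$-web.
\end{enumerate}
\end{maintheorem}

There have been two main lines of general polynomial-time isomorphism tests. For sparse graphs, the theorems of Luks on bounded degree~\cite{Luks} and of Ponomarenko on excluded minors~\cite{Ponomarenko} were unified by Grohe and Marx~\cite{GroheMarx}, who treated classes excluding a topological minor. For dense graphs, Grohe and Schweitzer~\cite{GroheSchweitzer} treated classes of bounded rank-width, which include the cographs. All these classes are tame (Proposition~\ref{prop:examples}), and our proof uses no structure theorem for minors or for rank-width. Table~\ref{table} summarizes the picture.

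\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}\hline
$\free\S$ & Structure & Isomorphism\\ \hline
$h$-tame for some $h$ & canonical decomposition trees & in $\mathsf P$\\ \hline
$h$-tame for no $h$ & flipped subdivisions of all graphs & can be GI-complete\\ \hline
\end{tabular}
\smallskip
\caption{The two alternatives for an arbitrary collection $\S$.}\label{table}
\end{table}

So, unless graph isomorphism is in $\mathsf P$, the question of~\cite{source} has a negative answer when ``interpretation'' is understood as in (ii). Two limitations are unavoidable at this level of generality.
\begin{itemize}
\item One cannot ask for a single first-order interpretation. Subdivide each edge of $K_n$ exactly $n$ times, for every $n$, and close under induced subgraphs. This class is GI-complete. It is also nowhere dense, hence stable~\cite{Adler}, so no first-order interpretation produces all graphs from it.
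\item One cannot replace (ii) by GI-completeness. If graph isomorphism is not in $\mathsf P$, there are hereditary classes of intermediate complexity~\cite{Otachi}.
\end{itemize}
The paths in our webs need not have equal lengths, so the encoding need not preserve automorphisms. In~\cite{source} cographs are separated from arbitrary graphs by a missing automorphism group. We leave the finite counterpart open.

\begin{question}
Suppose some finite group is not the automorphism group of any graph in $\free\S$. Is isomorphism on $\free\S$ in $\mathsf P$?
\end{question}

The algorithm singles out one vertex at a time, refines the resulting partition as far as group-theoretic methods allow, and keeps what all these refinements have in common. This plan comes from the work of Grohe, Neuen and Wiebking~\cite{GNW} and Neuen~\cite{Neuen} on sparse graphs. Our refinement uses representations of small dimension, following \cite{BGM,EP}, and it ends in a partition that is quasirandom in the sense of Gowers~\cite{Gowers}. The main new work is to construct a web whenever the flip of the common partition is connected.

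Several other ideas have precedents. Flips were used for isomorphism testing in~\cite{GroheNeuen}, and VC dimension in~\cite{RS}. Flipped subdivisions of bounded length, and the word web, appear in the study of monadic stability~\cite{Dreier}. Majorities over nearly homogeneous sets come from~\cite{MS}. Random sampling was used to find induced subdivisions by K\"uhn and Osthus~\cite{KO}.

Section~\ref{sec:prel} collects the tools and introduces closed partitions. Section~\ref{sec:simple} shows that a certain decomposition yields a polynomial-time isomorphism test. Section~\ref{sec:rich} shows that only webs obstruct this decomposition, and proves Theorem~\ref{thm:main}.

\section{Notation and background}\label{sec:prel}

Graphs are finite and simple, and $V$ is the vertex set of $\G$. Two sets of vertices \define{touch} if they intersect or are joined by an edge. The class of $x$ in a partition $\A$ is $[x]_\A$, and $\A\vee\B$ is the finest common coarsening of $\A$ and $\B$. The density of a set $N$ in a set $C$ is $|N\cap C|/|C|$. For a binary relation $T$ we write $T(x)=\{y:T(x,y)\}$.

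\paragraph{Combinatorial tools.}
Let $\N$ be a family of subsets of an $n$-element set, of VC dimension at most $d$.
\begin{itemize}
\item We have $|\N|\le(n+1)^d$ (the Sauer--Shelah lemma), and the dual family has VC dimension less than $2^{d+1}$~\cite{Assouad}.
\item For $\gamma>0$, the family is covered by at most $g(d,\gamma)$ Hamming balls of radius $\gamma n$ centered at its members~\cite{Haussler}.
\item The \define{one-inclusion graph}, which joins two members of $\N$ if they differ in exactly one element, has an orientation of out-degree at most $d$~\cite{HLW}.
\end{itemize}
A hereditary class in which closed neighborhoods have unbounded VC dimension contains all bipartite, all co-bipartite, or all split graphs~\cite{Bousquet}. By Mader's theorem~\cite{Mader}, every graph of sufficiently large average degree has a subdivision of $K_h$ as a subgraph.

We use the Lov\'asz local lemma in the following form~\cite{HSS}. Suppose that bad events are determined by independent random variables, that each has probability at most $\delta$ and shares variables with at most $\Delta\geq 1$ others, and that $4\delta\Delta\le1$. Then with positive probability none occurs. Moreover, every event $E$ sharing variables with at most $\Delta$ bad events satisfies
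\begin{equation}\label{eq:lll}
\Pr(E\mid\text{no bad event})\le(1-2\delta)^{-\Delta}\Pr(E).
\end{equation}

\paragraph{Groups.}
Fix a constant $c$. A \define{$\Gamma$-group} is a finite group whose non-abelian composition factors have order at most $c$. This class is closed under subgroups, quotients and extensions. A primitive $\Gamma$-group of degree $b$ has order at most $b^{\nu}$, where $\nu$ depends only on $c$~\cite{BCP}. A \define{$\Gamma$-coset} is a set of bijections $\Omega\to\Omega'$ that is empty or has the form $\kappa\Delta$ for a $\Gamma$-group $\Delta\le\mathrm{Sym}(\Omega)$. It is given by $\kappa$ and generators of $\Delta$. By Luks's method \cite{Luks,LuksSurvey}, in polynomial time we can intersect two $\Gamma$-cosets, and find the members of a $\Gamma$-coset that carry one given string to another. A \define{string} on $\Omega$ is a function from $\Omega$ to a finite alphabet.

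\paragraph{Colorings.}
An \define{expansion} $\EG$ of $\G$ is a finite structure with unary and binary relations that has $\G$ as one of its sorts. We add a family of subsets of $V$ to an expansion as a new sort, together with the membership relation.

Fix $k=50$. Given a partition $\PP$ of $V$, name its classes by unary predicates and run the $k$-dimensional Weisfeiler--Leman algorithm on $\EG$. It first colors $k$-tuples by their atomic types. In each round it adds to the color of $\bar x$ the multiset, over all elements $y$, of the $k$-tuples of colors obtained by substituting $y$ into each position of $\bar x$. The stable result assigns a \define{$\PP$-color} to each tuple of length at most $k$. Refining $\PP$ refines this coloring. A relation or matrix is \define{$\PP$-invariant} if it depends only on $\PP$-colors.

Two tuples have the same color if and only if they satisfy the same formulas of counting logic with $k+1$ variables~\cite{CFI}. In particular, the number of extensions of a tuple to a given color depends only on the color of the tuple. We refer to this as \define{regularity}. Products of invariant matrices are invariant, and so are distance and connectivity in invariant graphs.

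The next definition depends on an integer $t$, which will be a large constant.

\begin{definition}
A partition $\A$ of $V$ is \define{closed} in $\EG$ if its classes are exactly the $\A$-color classes of vertices and, for each class $C$, every $\A$-invariant complex $C\times C$ matrix of rank at most $t$ is constant.
\end{definition}

A closed partition $\A$ is equitable, and the $\A$-invariant sets of vertices are the unions of classes. If an element of $\EG$ is such a union, or a pair of such unions, then no other element has its $\A$-color. For a tuple $a$ of elements of this kind, the $\A$-color of $(a,x)$ therefore depends only on $[x]_\A$.

\begin{lemma}\label{lem:closed}
Let $\A$ be closed, with classes $C$ and $D$.
\begin{enumerate}
\item[(a)] An invariant equivalence relation on $C$ has blocks of equal size, and it has either one block or more than $t$. In particular, $|C|=1$ or $|C|>t$.
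\item[(b)] If $E$ is an invariant positive semidefinite $C\times C$ matrix with $E\mathbf 1=0$, then its eigenvalues are at most $\operatorname{tr}(E)/t$.
\item[(c)] If $R\subseteq C\times D$ is invariant and has density greater than $t^{-1/2}$, then any two vertices of $C$ are joined by a walk of length four in the bipartite graph $R$.
\item[(d)] If $\B$ is closed too, then so is $\A\vee\B$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), the rank of an equivalence relation is its number of blocks. For (b), the projection onto an eigenspace with non-zero eigenvalue is a polynomial in $E$. It is thus invariant, and it is not constant, so its rank exceeds $t$.

For (c), let $\sigma$ be the density and $J$ the all-ones matrix. Write $RR^{\mathsf T}/(\sigma^2|C||D|)=J/|C|+E$. Then (b) applies to $E$, and $\operatorname{tr}E<1/\sigma$. Hence $\operatorname{tr}E^2<1/(\sigma^2t)<1$. Since $E^2$ is positive semidefinite with constant diagonal, its entries are smaller than $1/|C|$ in absolute value. So $(J/|C|+E)^2=J/|C|+E^2$ has positive entries.

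For (d), the $(\A\vee\B)$-color of a vertex is constant on the classes of $\A$ and of $\B$, hence on those of $\A\vee\B$. Let $M$ be an $(\A\vee\B)$-invariant matrix of rank at most $t$ on a class. The Gram matrix of the rows indexed by an $\A$-class is $\A$-invariant and has rank at most $t$. It is therefore constant, and these rows are equal. The same holds for $\B$, so all rows of $M$ are equal. The same argument applies to the columns.
\end{proof}

\section{\texorpdfstring{$\free\S$}{Free(S)} that are structurally simple}\label{sec:simple}

We first explain how to make a partition $\PP$ closed. For each $\PP$-color class $C$ of vertices, the invariant $C\times C$ matrices form an algebra closed under adjoints. Call a primitive central idempotent of this algebra \define{small} if its rank is at most $t^2$. For instance, $J/|C|$ is small. A \define{splitting step} replaces $\PP$ by the partition in which two vertices are together if they have the same color and the same row in every small idempotent. The result does not depend on how the classes were named. The algebra has a basis of $0/1$ matrices, so its idempotents can be computed exactly, as matrices of algebraic numbers, in polynomial time~\cite{FR}.

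\begin{lemma}\label{lem:split}
A partition that is unchanged by a splitting step is closed.
\end{lemma}
\begin{proof}
Let $e$ be a primitive central idempotent on a class $C$. Its ideal is a full matrix algebra of some degree $n_e$, acting with some multiplicity $m_e$. Thus $e$ has rank $n_em_e$, and every non-zero member of the ideal has rank at least $m_e$. By regularity an invariant matrix is determined by one column, so $n_e^2\le n_em_e$. If $M$ is invariant of rank at most $t$ and $eM\ne0$, then $n_e\le m_e\le t$, and $e$ is small. By assumption all rows of such an $e$ are equal. Hence all rows of $M=\sum_e eM$ are equal. The same holds for its transpose.
\end{proof}

\begin{definition}\label{def:decomposable}
A hereditary class is \define{decomposable} if, for some $t$, there is a polynomial-time algorithm as follows. Its input is a graph $\G$ of the class with at least two vertices and a partition $\PP$ of $V$. Its output is a non-empty sequence of expansions of $\G$. Every isomorphism between two inputs, which may permute classes, extends to the outputs. For $u\in V$, let $\PP_u$ be obtained from $\PP$ by making $\{u\}$ a class and then applying splitting steps exhaustively in each expansion in turn. We require that $F_\QQ$ be disconnected, where $\QQ=\bigvee_{u\in V}\PP_u$.
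\end{definition}

Such an algorithm gives each graph a canonical \define{decomposition tree}, which plays the role that the decomposition tree of a cograph plays in~\cite{source}. A node is a set $Y\subseteq V$ with a partition $\PP_Y$. The root is $V$ with the trivial partition. If $|Y|>1$, the algorithm applied to $(\G[Y],\PP_Y)$ yields a refinement $\QQ_Y$ of $\PP_Y$. The children of $Y$ are the components of $F_{\QQ_Y}$, each with the restriction of $\QQ_Y$. The edges between different children are determined by the pairs of classes of density greater than $1/2$.

To compare two such trees we need the following lemma. It is a version of results of Miller~\cite{Miller} and of Schweitzer and Wiebking~\cite{SW}. We include a proof because our groups may have large cyclic composition factors.

\begin{lemma}\label{lem:strings}
Let $K$ be a $\Gamma$-coset of bijections $\Omega\to\Omega'$. Let $\X,\X'$ be multisets of strings on $\Omega,\Omega'$, and let $\Theta$ be any permutation group on the alphabet. In polynomial time we can compute the coset of those $\kappa\in K$ for which $\X$ and $\{f'\circ\kappa:f'\in\X'\}$ give the same multiset of $\Theta$-orbits.
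\end{lemma}
\begin{proof}
The \define{trace} of $f$ on $U\subseteq\Omega$ is the $\Theta$-orbit of $f|_U$. Equality of traces can be tested in polynomial time with a chain of point stabilizers in $\Theta$. We solve a more general task recursively. We are given disjoint sets $U,W$ that are invariant under the group of $K$, such that all strings $f$ and $f'\circ\kappa$ have the same trace on $U$. We must find the $\kappa$ for which the two multisets of traces on $U\cup W$ agree. The lemma is the case $U=\emptyset$, $W=\Omega$.

If $|W|=1$, the common trace has at most one extension to $U\cup W$ for each letter. The group permutes these extensions, and we only have to match their multiplicities. This is an ordinary string problem.

Next suppose that $W$ is divided into smaller invariant sets $W_1,\dots,W_b$. We treat them in order. Let $K_l$ be the solution for $U_l=U\cup W_1\cup\dots\cup W_l$. Divide $\X$ and $\X'$ into parts $\X_i$ and $\X'_j$ according to the trace on $U_l$. Each $\kappa\in K_l$ induces a bijection $i\mapsto\kappa(i)$ of the indices. For all $i,j$, solve the task for $\X_i,\X'_j,U_l,W_{l+1}$ and the coset $\{\kappa\in K_l:\kappa(i)=j\}$, and call the result $K_{ij}$. Then
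\[K_{l+1}=\{\kappa\in K_l:\kappa\in K_{i\kappa(i)}\text{ for all }i\}.\]
This set is computed by Luks's recursion on the set of indices. Indeed, the condition defines a coset on every invariant set of indices, and on a single index it is an intersection of $\Gamma$-cosets.

Finally, if the group is transitive on $W$, take a system of $b>1$ blocks on which it acts primitively. Divide $K$ into at most $b^\nu$ cosets of the kernel of this action, apply the previous case to each, and take the union.

Since $\sum_{i,j}|\X_i||\X'_j|=|\X||\X'|$, induction shows that at most $|\X||\X'||W|^{\nu+1}$ calls have $|W|=1$. So the running time is polynomial.
\end{proof}

Suppose $\Theta$ is trivial and the strings are distinct. Then the lemma turns a $\Gamma$-coset on $\Omega$ into a $\Gamma$-coset of bijections $\X\to\X'$. We call this \define{transport}. From now on $c$ is chosen, by Jordan's theorem, so that every finite subgroup of $\mathrm{GL}_{t^2}(\mathbb C)$ is a $\Gamma$-group.

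\begin{lemma}\label{lem:track}
Let $\Phi$ be a set of isomorphisms from $(\EG,\PP)$ to $(\EG',\PP')$. Suppose we are given a $\Gamma$-coset that contains all bijections $\PP\to\PP'$ induced by $\Phi$. In polynomial time, and without knowing $\Phi$, we can compute such a coset for the partitions obtained by one splitting step.
\end{lemma}
\begin{proof}
An initial color is a string on $\PP$, which records the atomic type and the positions lying in each class. If $\Omega$ is the set of colors in one round, then a color in the next round is a string on $\Omega\sqcup\Omega^k$. Repeated transport gives a suitable coset on the stable colors.

Let $R_e$ be the set of distinct rows of a small idempotent $e$. Their inner products are entries of $e$, and they span a space of dimension at most $t^2$. We can list all isometries between two such sets by trying all images of a basis. The isometry group of $R_e$ is a $\Gamma$-group.

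Regard each small idempotent as a string on the stable colors, labeled also by the isometry type of $R_e$. Transport gives a coset $K$ on the small idempotents. Now take all bijections $\bigsqcup R_e\to\bigsqcup R_{e'}$ that, for some $\kappa\in K$, map each $R_e$ isometrically onto $R_{\kappa(e)}$. They form a $\Gamma$-coset, since its group is an extension of the group of $K$ by a product of isometry groups. It contains the maps induced by $\Phi$. Each new class is described by the subset of $\bigsqcup R_e$ consisting of its rows, so one more transport finishes the proof.
\end{proof}

\begin{theorem}\label{thm:algorithm}
Isomorphism on a decomposable class is decidable in polynomial time.
\end{theorem}
\begin{proof}
Build the decomposition trees of the two input graphs. By a global isomorphism we mean an isomorphism from one of the two graphs to itself or to the other.

Let $Y,Y'$ be inner nodes of the same depth, in either tree, and let $u\in Y$ and $u'\in Y'$. We compute a $\Gamma$-coset $K_{u,u'}$ of bijections $\QQ_Y\to\QQ_{Y'}$ that contains all those induced by global isomorphisms taking $u$ to $u'$. To do so, follow the two branches from the roots. At each node we single out $u$, perform splitting steps, coarsen to $\QQ$, and restrict to the child containing $u$. Lemma~\ref{lem:track} handles the splitting steps. In the other three operations the new classes are strings on the old ones, so transport applies. If the two computations take different numbers of steps, we return the empty set.

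Working up from the leaves, we now compute sets $L(Y,Y')$ of bijections $\PP_Y\to\PP_{Y'}$, for all nodes of equal depth, such that:
\begin{enumerate}
\item each member is induced by an isomorphism between the subgraphs on $Y$ and $Y'$;
\item each global isomorphism taking $Y$ to $Y'$ induces a member;
\item the sets contain the identities and are closed under composition and inverses.
\end{enumerate}
For leaves this is trivial. Suppose it is done one level further down. Call two nodes there equivalent if $L$ is non-empty on them, and choose a representative $Z_0$ of each equivalence class. Let the alphabet be the disjoint union of the sets $\PP_{Z_0}$ and a blank, and let $\Theta=\prod L(Z_0,Z_0)$. A child $Z$ of $Y$ gives a string $f_Z$ on $\QQ_Y$: use a member of $L(Z,Z_0)$ on the classes meeting $Z$, and the blank elsewhere. Then $f_{Z'}\circ\kappa\in\Theta f_Z$ if and only if $\kappa$ restricts to a member of $L(Z,Z')$.

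For all $u,u'$, use Lemma~\ref{lem:strings} to find the $\kappa\in K_{u,u'}$ that match the strings of the children, preserve the pairs of classes of density greater than $1/2$, and respect the coarser partitions $\PP_Y,\PP_{Y'}$. For each such $\kappa$, the isomorphisms of the children combine into an isomorphism of the subgraphs on $Y$ and $Y'$. Let $L$ be generated, under composition and inverses, by the maps these $\kappa$ induce. Generators and coset representatives are found using a spanning forest on the nodes. Conditions (1)--(3) hold. The input graphs are isomorphic if and only if $L$ is non-empty on the two roots.
\end{proof}

\section{\texorpdfstring{$\free\S$}{Free(S)} that are structurally rich}\label{sec:rich}

We now show that a failure to decompose produces a web. Fix $h$ and an $h$-tame graph $\G$.

The class of $h$-tame graphs is hereditary. It omits the graphs obtained by subdividing each edge of $K_{2h}$ once and turning neither, one or both sides of the bipartition into cliques. So it omits a bipartite, a split and a co-bipartite graph, and its closed neighborhoods have bounded VC dimension. We will use three kinds of families of sets, each with VC dimension bounded in terms of $h$. Let $d$ be a common bound. The notation $o(1)$ refers to $t\to\infty$ with $h$ fixed, uniformly in all graphs, expansions and partitions. We take $t$ sufficiently large.

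The \define{completion} of a family of VC dimension at most $d$ consists of the subsets of $V$ that agree with some member on each set of at most $d+1$ vertices. It has the same VC dimension and is \define{complete}, that is, equal to its own completion. By the Sauer--Shelah lemma it can be listed in polynomial time, adding one vertex at a time. Every expansion in this section contains the following two families:
\begin{itemize}
\item the completion $\N_1$ of $\{N[x]:x\in V\}$;
\item the completion $\N_2$ of $\{(N[x]\triangle N)\cup\{x\}:x\in V,\ N\in\N_1\}$.
\end{itemize}
The third kind of family appears in Lemma~\ref{lem:cells}. Below, a complete family always means one of these sorts of $\EG$.

Let $\maj_\A N$ be the union of the $\A$-classes in which $N$ has density greater than $1/2$.

\begin{lemma}\label{lem:majority}
There is $\varepsilon=o(1)$, with $\varepsilon\geq 1/t$, such that the following holds for every closed $\A$ and every member $N$ of a complete family $\N$. The density of $N$ in each class is at most $\varepsilon$ or at least $1-\varepsilon$, and $\maj_\A N\in\N$.
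\end{lemma}
\begin{proof}
Let $\D$ be the $\A$-color class of $N$. Suppose $N$ has density $\sigma\in[\gamma,1-\gamma]$ in a class $C$. Let $M$ be the $C\times\D$ incidence matrix, and let $E=(M-\sigma J)(M-\sigma J)^{\mathsf T}$. By Lemma~\ref{lem:closed}(b), the eigenvalues of $E$ are at most $|C||\D|/t$.

Put $g=g(d,\gamma/4)$. At least $|\D|/g$ members of $\D$ differ from some $N_0\in\D$ on at most $\gamma|C|/4$ vertices of $C$. Their columns in $M-\sigma J$ have inner product at least $(\sigma(1-\sigma)-\gamma/4)|C|\ge\gamma|C|/4$ with the column of $N_0$. Hence $E$ has an eigenvalue at least $\gamma^2|C||\D|/(16g)$, and $t\le16g/\gamma^2$. This proves the first claim.

By regularity, a uniform member of $\D$ agrees with $\maj_\A N$ at any given vertex with probability at least $1-\varepsilon$. As $(d+1)\varepsilon<1$, completeness gives the second claim.
\end{proof}

So for closed $\J$ the flip $F_\J$ is $h$-sparse, and it contains no induced $h$-web. Let $T_\J$ be the relation of being equal or adjacent in $F_\J$. Its rows $T_\J(x)=(N[x]\triangle\maj_\J N[x])\cup\{x\}$ belong to $\N_2$. A vertex that forms a class by itself is isolated in $F_\J$. Between any two other classes, $T_\J$ has density at most $\varepsilon$.

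The next lemma says that a set which is nearly invariant for two partitions is nearly invariant for their join. The sampling in its proof is adapted from Haussler's proof of the packing lemma~\cite{Haussler}.

\begin{lemma}\label{lem:join}
Let $\A,\B$ be closed, let $W$ be a class of $\J=\A\vee\B$, and let $N$ belong to a complete family $\N$. Counting only vertices of $W$,
\[|N\triangle\maj_\J N|\le3\bigl(|N\triangle\maj_\A N|+|N\triangle\maj_\B N|\bigr).\]
\end{lemma}
\begin{proof}
All sets are counted inside $W$. Let $M\in\N$ be a union of $\A$-classes, and put $M'=\maj_\B M$ and $D=(M\triangle M')\cap W$. We claim that
\begin{equation}\label{eq:decay}
|M'\triangle\maj_\A M'|\le|D|/2.
\end{equation}
We may assume $D\neq\emptyset$. The density of $D$ is at most $\varepsilon$ in each $\B$-class. In each $\A$-class it is at most $\varepsilon$ or at least $1-\varepsilon$. Let $D_0$ be the part of $D$ in $\A$-classes of the first kind. The left side of \eqref{eq:decay} is at most $|D_0|+2\varepsilon|D|$, so it suffices to show that $|D_0|=o(|D|)$.

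Choose $(R,R')$ uniformly among the pairs with the $\J$-color of $(M,M')$. Put
\[f(R,y)=\Pr(y\in R\triangle R'\mid R),\qquad f'(R',y)=\Pr(y\in R\triangle R'\mid R').\]
Call $y\in(R\triangle R')\cap W$ \define{rare} if both values are at most $\sqrt\varepsilon$. By regularity, $f(M,y)$ is the density of $D$ in the set $Y$ of all $y'$ such that $(M,y')$ has the $\J$-color of $(M,y)$. This set is a union of $\A$-classes. So if $f(M,y)>\sqrt\varepsilon$, then $|D_0\cap Y|\le\varepsilon|Y|\le\sqrt\varepsilon|D\cap Y|$. In the same way, $f'(M',y)\le\varepsilon$ for all $y\in W$. Therefore $(M,M')$ has at least $|D_0|-\sqrt\varepsilon|D|$ rare elements, and by regularity so does every $(R,R')$.

Independently, let $S$ contain each vertex of $W$ with probability $1/|D|$. With probability at least $(|D_0|/|D|-\sqrt\varepsilon)/3$, the sets $R\cap S$ and $R'\cap S$ differ in exactly one element, and it is rare. Orient the one-inclusion graph of the restriction of $\N$ to $S$ with out-degree at most $d$. Given $S$ and $R$, the probability that this event occurs with the edge directed away from $R\cap S$ is at most $d\sqrt\varepsilon$. The same holds for $R'$. Hence $|D_0|\le(6d+1)\sqrt\varepsilon|D|$, which proves \eqref{eq:decay}.

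Now let $N_0=N$, $N_1=\maj_\A N_0$, $N_2=\maj_\B N_1$, and so on alternately. These sets lie in $\N$. Let $\alpha=|N\triangle\maj_\A N|$ and $\beta=|N\triangle\maj_\B N|$. Since $N_2$ is the closest union of $\B$-classes to $N_1$, we have $|N_1\triangle N_2|\le\alpha+\beta$. By \eqref{eq:decay} and its mirror image, each later difference is at most half the previous one. So on $W$ the sequence becomes constant, at distance at most $3(\alpha+\beta)$ from $N$.

The limit is a union of classes of both partitions, so it is $\emptyset$ or $W$. Each $N_i$ has density at most $\varepsilon$ or at least $1-\varepsilon$ in $W$, and consecutive densities differ by at most $\varepsilon$. Hence the limit agrees with $\maj_\J N$ on $W$.
\end{proof}

\paragraph{Assembling a web.}
Suppose the vertices of a graph are divided into connected sets, called \define{objects}. The associated \define{contraction} is the relation $T(x,y)$ stating that the objects of $x$ and $y$ touch. For example, $T_\J$ is the contraction of $F_\J$ whose objects are single vertices. If $T$ is $\A$-invariant, call a pair $(x,y)$ \define{$\A$-heavy} for $T$ if $T$ has density greater than $1/2$ on $[x]_\A\times[y]_\A$. The next two lemmas concern the following situation.
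\begin{itemize}
\item[$(*)$] The partitions $\A,\B$ are closed, and $\J=\A\vee\B$. The relation $T$ is a $\J$-invariant contraction of $F_\J$ whose rows lie in a complete family. The set $Z$ has at most $14$ vertices, and the largest density $p$ of $T$ between two $\J$-classes meeting $Z$ is at most $\varepsilon$.
\end{itemize}
Let $p$ be attained on $[u]_\J\times W$, where $u\in Z$. By Lemma~\ref{lem:join}, after exchanging $\A$ and $\B$ if necessary, $T(u)$ and $\maj_\A T(u)$ differ on at least $p|W|/6$ vertices of $W$. At most $2\varepsilon p|W|$ of these lie in $\maj_\A T(u)$. Hence
\begin{equation}\label{eq:spread}
|(T(u)\cap W)\setminus\maj_\A T(u)|\ge p|W|/7.
\end{equation}

Let $a$ be the tuple of the sets $\maj_\A T(z)$ for $z\in Z$. We allow up to four further entries, each a pair of unions of $\A$-classes. Let $\D$ be the $\J$-color class of $a$. For $a'\in\D$ and a vertex $z$, let
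\[C_z(a')=\{z':(a',z')\text{ has the $\J$-color of }(a,z)\}.\]
Each $C_z(a)$ is a union of $\A$-classes. For $y\in Z$ it is contained in $\maj_\A T(y)$ or disjoint from it. By Lemma~\ref{lem:majority} and regularity, for $y\in Z$,
\begin{equation}\label{eq:predict}
\text{the density of $T$ on $C_y(a')\times C_z(a')$ is }
\begin{cases}\ge1-\varepsilon&\text{if $(y,z)$ is $\A$-heavy,}\\ \le\varepsilon&\text{otherwise.}\end{cases}
\end{equation}

Fix $q\in Z$ and distinct $z_0,\dots,z_l\in Z$ with $z_l=u$. A \define{center} at $a'$ is a uniform vertex of $C_q(a')$. An \define{arm} at $a'$ is a random tuple $(z'_0,\dots,z'_l)$, drawn from some specified distribution in which each $z_i'$ is uniform in $C_{z_i}(a')$.

Given a center and $m$ arms, consider disjoint connected sets $L_1,\dots,L_m$ in $F_\J$. We require that $L_j$ lie in the union of the objects of the $j$th arm and contain the object of its last entry. These sets form a \define{spider} in either of two cases.
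\begin{itemize}
\item \emph{Star type.} No two of them touch, and the center lies outside them and has a neighbor in each.
\item \emph{Clique type.} There are pairwise adjacent vertices $c_j\in L_j$, and there are no other edges between different sets.
\end{itemize}

\begin{lemma}\label{lem:sampling}
Suppose that for each fixed $m$, uniformly in $a'\in\D$, a center and $m$ arms chosen independently at $a'$ carry a spider of a fixed type with probability $1-o(1)$. Then $F_\J$ contains an induced $h$-web.
\end{lemma}
\begin{proof}
Extend each arm at $a'$ by a \define{tip}. This is a uniform vertex of $T(z'_l)\cap W$ outside the entry of $a'$ that corresponds to $\maj_\A T(u)$. Let $\pi_{a'}$ be the distribution of the tip, and let $\eta=7\varepsilon$. By \eqref{eq:spread} and \eqref{eq:predict},
\[\pi_{a'}(w)\le\frac{\eta}{p|W|}\quad\text{for all }w\in W.\]
If $a'$ is uniform in $\D$, then by regularity the center, the tip and each entry of the arm are uniform in $\J$-classes meeting $Z$.

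Let $K$ be a large constant depending on $h$, and let $n=\lceil\sqrt\eta/p\rceil$. Then $n\to\infty$ and $np=o(1)$. Choose independent uniform $a_1,\dots,a_n\in\D$, and a center $q_i$ at each $a_i$. Form a graph $H$ on $\{1,\dots,n\}$ by including each edge $ij$ independently with probability
\[\frac{K|W|}{n}\sum_{w}\pi_{a_i}(w)\pi_{a_j}(w)\le K\sqrt\eta<1.\]
For each edge $ij$, choose $w$ with probability proportional to $\pi_{a_i}(w)\pi_{a_j}(w)$. Then choose extended arms $A_{ij}$ at $a_i$ and $A_{ji}$ at $a_j$, independently, conditioned on having tip $w$. Given only $a_i$, each edge $ij$ is present independently with probability $K/n$, and the arms $A_{ij}$ are independent with their original distribution.

We say that $q_i$ and the arms $A_{ij}$ belong to $i$. A \define{conflict} is a $T$-related pair of entries belonging to different indices, other than a pair from $A_{ij}$ and $A_{ji}$. An edge $ij$ uses $q_i,q_j,A_{ij},A_{ji}$. We count conflicts among the entries used by one or two edges.

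Given that two disjoint edges are present, the entries of one are independent of those of the other, and each entry is uniform in its class. So the expected number of conflicts between disjoint edges is $O(n^2p)=o(n)$.

Now condition on $a_i$ and on the presence of $ij$. The tip has distribution at most $\eta/p$ times the uniform one. The data belonging to $j$ are obtained by conditioning the uniform experiment on this tip. Hence $q_j$ and each entry of $A_{ji}$ have distribution at most $\eta/p$ times the uniform one. Each of them is therefore $T$-related to a given vertex, from a class meeting $Z$, with probability at most $\eta$. They are independent of $q_i$ and of everything used by another edge at $i$. So the expected number of conflicts within one edge, or between two incident edges, is $O(n\eta)=o(n)$.

Delete an edge for each conflict counted. Also delete all edges at each index whose center and arms carry no spider of the given type. The degrees are binomial with mean less than $K$, so this removes $o(n)$ edges in expectation. In some outcome at least $Kn/4$ edges remain. By Mader's theorem they contain a subdivision $H_0$ of $K_h$.

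For an edge $ij$ of $H_0$, let $L_{ij}$ be the set of the spider at $i$ that lies on $A_{ij}$. Let $B_{ij}$ be the union of $L_{ij}$, $L_{ji}$ and the object of the tip. This set is connected. As there are no conflicts, the only contacts between different sets $B_{ij}$, and in the star case with centers, are those prescribed by the spiders.

For the star type, take a shortest path from $q_i$ to $q_j$ through each $B_{ij}$. The result is an induced subdivision of $H_0$ with every edge subdivided. For the clique type, take a shortest path in $B_{ij}$ between its two clique vertices. These vertices are distinct, since otherwise $A_{ji}$ would conflict with another arm at $i$. The result is the line graph of such a subdivision.
\end{proof}

\begin{lemma}\label{lem:short}
Let $Z'\subseteq Z$ be $T$-connected and contain $u$ and an $\A$-heavy pair. Choose an $\A$-heavy pair $(q,z_0)$ and a $T$-path $z_0,\dots,z_l=u$ in $Z'$ with $l$ minimal, taking $q=z_0$ if $(z_0,z_0)$ is heavy. If the object of $q$ is a single vertex, then $F_\J$ contains an induced $h$-web.
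\end{lemma}
\begin{proof}
Let an arm at $a'$ be a uniform tuple $\bar z'$ such that $(a',\bar z')$ has the $\J$-color of $(a,\bar z)$. By minimality, none of $z_1,\dots,z_l$ is in a heavy pair within $Z'$. Take $L_j$ to be the union of the objects of the $j$th arm. If $q\ne z_0$, then \eqref{eq:predict} gives a spider of star type with probability $1-o(1)$.

If $q=z_0$, it gives a spider of clique type, provided the first entries of the arms are distinct. This holds with probability $1-o(1)$ unless $[z_0]_\A$ is a singleton. In that case $T(z_0)$ is a union of $\A$-classes. Then $z_0\ne u$ by \eqref{eq:spread}, and $(z_0,z_1)$ is heavy, contrary to minimality. So Lemma~\ref{lem:sampling} applies in both cases.
\end{proof}

Taking $T=T_\J$ and $Z'=Z$, we obtain the following from the tameness of $\G$.
\begin{itemize}
\item[$(\dagger)$] Let $\A,\B$ be closed and $\J=\A\vee\B$. Let $Z$ be a connected set of at most $14$ vertices of $F_\J$ that meets no singleton class of $\J$. Then $Z$ does not contain both an $\A$-heavy pair and a $\B$-heavy pair for $T_\J$.
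\end{itemize}

\paragraph{Hubs and cells.}
From here through Lemma~\ref{lem:long} we assume the following. We have $|V|\ge2$. For each $v\in V$ we have a closed partition $\PP_v$ in which $\{v\}$ is a class. For $\QQ=\bigvee_v\PP_v$, the graph $F=F_\QQ$ is connected. Adjacency and distance now refer to $F$.

Let $\A$ be a closed refinement of $\QQ$. A vertex $x$ is \define{$\A$-visible} if $T_\QQ(x)$ contains more than half of some $\A$-class. Any $x'\in T_\QQ(x)$ in such a class is a \define{partner} of $x$. The pair $(x,x')$ is then $\A$-heavy for $T_\QQ$, and $x'$ is visible too. Visibility is preserved when $\A$ is refined. The vertex $v$ is $\PP_v$-visible. No vertex is $\QQ$-visible, because $F$ has no isolated vertex. If $x$ is not $\A$-visible, then $\maj_\A N[x]=\maj_\QQ N[x]$, and so $T_\A(x)=T_\QQ(x)$.

Let $\B_x$ be the join of all $\PP_v$ for which $x$ is $\PP_v$-visible. A \define{hub} is a partition $\B_x$ such that no $\B_y$ is strictly coarser. The \define{core} of a hub is its set of visible vertices.

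\begin{lemma}\label{lem:hubs}
There are at least two hubs, and their cores are non-empty. The join of two distinct hubs has no visible vertex. The least distance $r$ between the cores of distinct hubs is at least $12$.
\end{lemma}
\begin{proof}
Suppose $x$ is visible for $\A$ and for $\B$, but not for $\J=\A\vee\B$. Then $T_\J(x)=T_\QQ(x)$, and $x$ together with its two partners contradicts $(\dagger)$. It follows by induction that $x$ is $\B_x$-visible. In particular, cores are non-empty.

Each $\PP_v$ refines $\B_v$ and hence some hub. If there were only one hub it would equal $\QQ$, which has no visible vertex.

If $x$ is visible for the join $\J$ of two distinct hubs, then it is visible for every $\PP_v$ refining $\J$. So $\J$ refines $\B_x$, contrary to the definition of a hub. Thus $\J$ has no visible vertex, and $F_\J=F$. Finally, a path of length at most $11$ between the two cores, together with partners of its ends, would contradict $(\dagger)$.
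\end{proof}

Let $\rho=\lfloor r/2\rfloor-3$. A vertex is within distance $\rho+1$ of at most one core, which we call its \define{owner}. Consider the vertices whose distance from the union of the cores lies between $1$ and $\rho$. The components of the subgraph they induce are the \define{cells}. Distinct cells do not touch. Let $T^*$ be the contraction of $F$ whose objects are the cells and the remaining single vertices. If $x$ is in a cell, then every vertex of $T^*(x)$ has the same owner as $x$.

\begin{lemma}\label{lem:cells}
The VC dimension of the rows of $T^*$ is bounded in terms of $h$.
\end{lemma}
\begin{proof}
Divide $T^*$ into four blocks according to which coordinates lie in cells. It suffices to bound each block or its transpose. Outside the cells $T^*$ agrees with $T_\QQ$, whose rows lie in $\N_2$. Between cells it is an equivalence relation.

Suppose that neighborhoods of cells shatter a large set of vertices outside the cells. By Ramsey's theorem, $h$ of these vertices form a clique or an independent set. For each pair of them, take a cell adjacent to just this pair among the $h$, and a shortest path between the two vertices through that cell. This is an induced $h$-web in $F$, a contradiction.
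\end{proof}

The cores may be arbitrarily far apart, so we have to keep long paths from touching. A union bound is too weak for this. The next lemma uses quasirandomness to let each path forget its position regularly, which makes the local lemma applicable. Two classes are \define{adjacent} if some edge joins them.

\begin{lemma}\label{lem:link}
Let $\A$ be a closed refinement of $\QQ$, and let $U$ be a union of $\A$-classes with no visible vertex. Let $\mathcal O$ be a set of classes outside $U$, and suppose that only $O(1)$ classes in $U$ are adjacent to members of $\mathcal O$. A \define{request} is a quadruple of classes $(D,C,C',D')$ such that $D,D'\in\mathcal O$, the pairs $D,C$ and $C',D'$ are adjacent, and $C,C'$ are joined by a path of classes in $U$.

Each request has a distribution on quadruples $(y,v,v',y')\in D\times C\times C'\times D'$, with uniform marginals and with $yv$ and $v'y'$ edges, such that the following holds for every fixed $m$. Choose independently quadruples $(y_j,v_j,v'_j,y'_j)$ for at most $m$ requests, possibly repeated, and at most $m$ further uniform vertices from classes in $\mathcal O$. Then with probability $1-o(1)$ there are connected sets $P_j\subseteq U$, no two touching, such that $P_j$ contains $v_j,v_j'$ and touches none of the chosen vertices outside $U$ except $y_j,y'_j$.
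\end{lemma}
\begin{proof}
Different components of the graph of classes in $U$ do not touch, so we may assume that this graph is connected. Call a class in $U$ \define{special} if it is adjacent to a member of $\mathcal O$. We will choose a random walk from $v$ to $v'$, and then let $y,y'$ be uniform neighbors of $v,v'$ in $D,D'$.

Suppose first that $F[U]$ is disconnected. Every component meets every class, so by Lemma~\ref{lem:closed}(a) there are more than $t$ components. Start at a uniform $v\in C$ and walk randomly along a shortest path of classes to $C'$. With probability $1-o(1)$ different walks lie in different components. Each walk has $O(1)$ vertices in special classes, and each of these touches an independently chosen vertex with probability at most $\varepsilon$. This proves the lemma in this case.

Now let $F[U]$ be connected, and put $\delta=\max(\varepsilon,t^{-1/2})$. A \define{shape} $B$ is an invariant relation assigning to each vertex $x$ of some class in $U$ a connected set $B(x)\subseteq U$ containing $x$. An \define{obstacle} is the map $y\mapsto\{y\}$ on a class in $\mathcal O$. Two such maps $B,B'$ \define{collide} if the pairs $(x,x')$ for which $B(x)$ touches $B'(x')$ have density greater than $\delta$.

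The shapes $x\mapsto\{x\}$ collide neither with each other nor with obstacles. Extend them to a maximal set $\mathcal T$ of shapes in which no member collides with itself, with another member, or with an obstacle. Call the sets $B(x)$ with $B\in\mathcal T$ \define{patches}. Define an invariant graph $F^*\supseteq F[U]$ by joining $x$ and $y$ if a patch containing $x$ touches a patch containing $y$.

Call a class \define{exceptional} if it is special or $F^*$-adjacent to a special class. We claim that every other class $C$ in $U$ has $F^*$-diameter at most $12$. For $x\in C$ let $B^+(x)$ be the closed $F^*$-neighborhood of $x$. This defines a shape. If it belonged to $\mathcal T$, then $B^+(x)$ would be a patch containing $x$, and so would contain all its neighbors in $U$. Then $B^+(x)=U$, and $B^+$ would collide with itself. So $B^+\notin\mathcal T$. Since $C$ is not exceptional, $B^+$ collides with no obstacle. By maximality it collides with itself or with a member of $\mathcal T$. This gives an invariant relation of density greater than $\delta$ whose pairs have $F^*$-distance at most $3$. The claim follows from Lemma~\ref{lem:closed}(c).

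Given a request, fix a shortest path $C=C_0,\dots,C_s=C'$ in the graph of classes under $F^*$-adjacency. Only $O(1)$ of these classes are exceptional. Start at a uniform $v\in C_0$. On arriving in $C_i$, do the following.
\begin{enumerate}
\item If $C_i$ is not exceptional, choose a fresh uniform vertex of $C_i$. Move to it in at most $12$ steps of $F^*$, each time choosing uniformly a neighbor closer to it.
\item If $i<s$, move to a uniform $F^*$-neighbor in $C_{i+1}$.
\end{enumerate}
Let $v'$ be the final vertex. For each step choose two touching patches that witness it. Let their shapes depend only on the color of the step, and choose their base points uniformly among the valid ones. The $i$th \define{segment} consists of the arrival vertex in $C_i$ and the patches used in (1) and (2). The union of the segments is connected.

The distribution of each step is invariant. So, given the shape of a chosen patch, its base point is uniform in its class. Our bad events are that a segment touches a segment of another walk, or a chosen vertex outside $U$ not belonging to its walk. Each has probability $O(\delta)$. Discard the bad events of probability zero.

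The $i$th segment lies within bounded $F^*$-distance of $C_i$, and the paths of classes are shortest paths. So each segment occurs in $O(1)$ bad events, and only $O(1)$ segments can meet a special class. Because of the fresh vertices, the $i$th segment depends only on the random choices with index $i+O(1)$. Hence each bad event shares variables with $O(1)$ others.

Let $E$ be the event that sets $P_j$ as in the statement exist. It depends only on the quadruples and the further vertices, so it shares variables with $O(1)$ bad events. It holds whenever no bad event occurs. By \eqref{eq:lll}, $\Pr(E)\ge1-o(1)$.
\end{proof}

The \define{hub data} consist of the relation $T^*$, the completion of its family of rows, and the sort of all pairs $(X,C)$ in which $X$ is the core of a hub and $C$ is a class of that hub. The last sort comes with its two membership relations.

\begin{lemma}\label{lem:long}
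The partitions $\PP_v$ cannot all be closed in an expansion that contains their hub data.
\end{lemma}
\begin{proof}
Suppose they are. Let $\A,\B$ be hubs whose cores $X,Y$ are at distance $r$, and let $\J=\A\vee\B$. Recall that $F_\J=F$. Take a path $x_0,\dots,x_r$ from $X$ to $Y$, an $\A$-partner $x_{-1}$ of $x_0$, and a $\B$-partner $x_{r+1}$ of $x_r$. The classes $[x_0]_\A$ and $[x_r]_\B$ are not singletons, since $x_1\notin X$ and $x_{r-1}\notin Y$. We will find an induced $h$-web in $F$.

\paragraph{Case 1: $Y$ is a union of $\A$-classes, or $X$ is a union of $\B$-classes.}
By symmetry assume the former. Then $Y$ is a union of $\J$-classes. By the hub data, the equivalence relation $\B$ is $\J$-invariant.

Consider the subgraph on the vertices at distance at least $2$ from $Y$, and let $P$ be its component containing $x_0,\dots,x_{r-2}$. It contains more than half of $[x_{-1}]_\A$, hence all of it, so $P$ is $\A$-invariant. Let $U_0$ be the union of the $\B$-classes meeting $P$. This set is invariant for both $\A$ and $\B$, so it is a union of $\J$-classes. Its graph of $\B$-classes is connected.

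Choose $h$ independent uniform triples $(v_i,y_i,q_i)$ with the $\J$-color of $(x_{r-1},x_r,x_{r+1})$. Then $y_i,q_i\in Y$, the pair $(y_i,q_i)$ is $\B$-heavy for $T_\QQ$, and $v_i\notin Y$ is adjacent to $y_i$ and to $U_0$. The $\B$-heavy pairs have density at most $2\varepsilon$ between any two $\J$-classes. So we can fix the triples in such a way that no vertex of $\{y_i,q_i\}$ forms a heavy pair with a vertex of $\{y_j,q_j\}$ for $i\ne j$.

All classes in the rest of this case are $\B$-classes. Apply Lemma~\ref{lem:link} to $\B$, with $U=U_0\cup\bigcup_i[v_i]$ and with $\mathcal O$ consisting of the classes $[y_i]$ and $[q_i]$. Only the classes $[v_i]$ can be special. Use the requests $([y_i],[v_i],[v_j],[y_j])$ for $i<j$, and further vertices $q'_i\in[q_i]$. We get vertices $y_{ij}\in[y_i]$ for $j\neq i$, and connected sets joining $y_{ij}$ to $y_{ji}$.

Any two of the vertices $y_{ij},q_i'$ are independent, except for the pairs $y_{ij},y_{ji}$. So with probability $1-o(1)$ the independent pairs are $T_\QQ$-related exactly when they are heavy, and the $y_{ij}$ are distinct. Join $y_{ij}$ to $y_{ji}$ by a shortest path with interior in their connected set. If $(x_r,x_r)$ is $\B$-heavy, the vertices $y_{ij}$ form a clique for each $i$, and the paths form the line graph of a subdivided $K_h$. Otherwise the paths and the vertices $q_i'$ form a subdivided $K_h$.

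\paragraph{Case 2: neither condition holds.}
Suppose that an $\A$-class contains a vertex with owner $Y$. All its vertices have owners. They cannot all have owner $Y$, since $Y$ would then be $\A$-invariant. By Lemma~\ref{lem:closed}(a), the vertices with owner $Y$ therefore have density less than $1/t$ in every $\A$-class, and hence in every $\J$-class. The same is true of $X$ and $\B$.

It follows that $(*)$ holds for $T=T^*$ and
\[Z=\{x_{-1},x_0,x_1\}\cup\{x_\rho,\dots,x_{r-\rho}\}\cup\{x_{r-1},x_r,x_{r+1}\}.\]
Indeed, $T^*$ agrees with $T_\QQ$ outside the cells, and each vertex of $Z$ that lies in a cell has owner $X$ or $Y$. By symmetry we may assume that \eqref{eq:spread} holds for $\A$. Heaviness now refers to $T^*$. We distinguish three positions of $u$.

If $u\in\{x_{-1},x_0\}$, apply Lemma~\ref{lem:short} with $Z'=\{x_{-1},x_0\}$.

If $u\in\{x_1,x_\rho\}$, apply it with $Z'=\{x_{-1},x_0,u\}$. Here $(u,u)$ is not $\A$-heavy. Otherwise $[u]_\A$ would lie in one cell, and $T^*(u)$ would be $\A$-invariant, contrary to \eqref{eq:spread}. So the vertex $q$ of that lemma is $x_{-1}$ or $x_0$, and its object is a single vertex.

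It remains to treat $u=x_i$ with $i>\rho$. Add to the tuple $a$ the four pairs $(X,[x_j]_\A)$ for $j=-1,0,1,\rho+1$. In any $a'\in\D$ the corresponding entries have the form $(X',C_j)$, where $X'$ is the core of a single hub $\A'$ and $C_j=C_{x_j}(a')$ is a class of $\A'$. Since $a'$ has the color of $a$, we can fill in a path $C_0,\dots,C_{\rho+1}$ of $\A'$-classes with $C_j$ at distance $j$ from $X'$. Apply Lemma~\ref{lem:link} to $\A'$, with
\[U=C_1\cup\dots\cup C_\rho,\qquad\mathcal O=\{C_0,C_{\rho+1}\},\]
and the request $(C_0,C_1,C_\rho,C_{\rho+1})$. Only $C_1$ and $C_\rho$ are special.

Let $q=x_{-1}$. Let $\bar z$ list the vertices of $Z$ from $x_{\rho+1}$ to $u$ in order. We define arms for the sequence $x_0,x_1,\bar z$. Draw $(y,v,v',y')$ for the request. Then choose $\bar z'$ uniformly among the tuples starting with $y'$ for which $(a',\bar z')$ has the $\J$-color of $(a,\bar z)$. The arm is $(y,v,\bar z')$.

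Take $m$ independent arms. With probability $1-o(1)$, Lemma~\ref{lem:link} supplies sets $P_j$. Each $P_j$ lies in the cell of $v_j$. Let $L_j$ be the union of $\{y_j\}$, $P_j$ and the objects of $\bar z'_j$. This set is connected.

No pair of entries of $\bar z$ is $\A$-heavy, because they lie outside $X$ and those in cells have owner $Y$. So by \eqref{eq:predict}, with probability $1-o(1)$ the objects of different tuples $\bar z'_j$ do not touch. The vertex $y'_j$ is at distance $\rho+1$ from $X'$, and the later objects are at distance at least $\rho+2$. Hence the only possible contacts between different sets $L_j$ are between the vertices $y_j$. By \eqref{eq:predict} again, with probability $1-o(1)$ we have a spider. It is of clique type if $(x_0,x_0)$ is $\A$-heavy, and of star type otherwise. Lemma~\ref{lem:sampling} now gives an induced $h$-web.
\end{proof}

\begin{theorem}\label{thm:decomposable}
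The class of $h$-tame graphs is decomposable.
\end{theorem}
\begin{proof}
Given $\G$ and $\PP$, start with the expansion by $\N_1$ and $\N_2$. For each vertex $v$, let $\PP_v$ be $\PP$ with $v$ singled out. Repeat the following round. Apply splitting steps to every $\PP_v$ until it no longer changes, and let $\QQ=\bigvee_v\PP_v$. If $F_\QQ$ is disconnected, stop. Otherwise add the hub data to the expansion.

By Lemmas~\ref{lem:split} and~\ref{lem:long}, every round after the first properly refines some $\PP_v$. So we stop after at most $|V|^2$ rounds. The hub data are defined without arbitrary choices. By Lemma~\ref{lem:cells} they can be computed in time polynomial in $|V|$. The successive expansions are therefore as required by Definition~\ref{def:decomposable}.
\end{proof}

Theorems~\ref{thm:algorithm} and~\ref{thm:decomposable} together give the result stated in the introduction.

\begin{theorem}\label{thm:main}
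For every $h$, isomorphism of $h$-tame graphs is decidable in polynomial time. Hence every collection $\S$ of finite graphs satisfies at least one of the following:
\begin{enumerate}
\item[(i)] isomorphism on $\free\S$ is in $\mathsf P$;
\item[(ii)] for every $h$, some graph in $\free\S$ has an $h$-sparse flip containing an induced $h$-web.
\end{enumerate}
\end{theorem}

Finally, we check that this covers the classes of \cite{GroheMarx} and \cite{GroheSchweitzer}.

\begin{proposition}\label{prop:examples}
For every $m$ there is an $h$ such that all graphs with no subdivision of $K_m$ as a subgraph, and all graphs of rank-width at most $m$, are $h$-tame.
\end{proposition}
\begin{proof}
Both classes are hereditary, so it suffices to consider an $h$-sparse flip $F$ of a member $\G$.

In the first case, a flipped pair of non-singleton classes would span a subgraph of minimum degree at least $h-2$. For large $h$ this contradicts Mader's theorem. A flipped pair involving a singleton class is complete. So $F$ is a subgraph of $\G$, whereas every $h$-web contains a subdivision of $K_{h-1}$.

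In the second case, consider a cut of rank at most $m$ in $\G$. Give each vertex a type, consisting of its side and its neighborhood on the other side. There are at most $L=2^{m+1}$ types. Give each class a most frequent type of its vertices, and let $h>L^2$. Let $x,y$ lie on opposite sides, in classes $C,D$. At least one of the pairs $(x,D)$, $(C,y)$, $(C,D)$ has its two types on opposite sides. The adjacency between these two types accounts for at least a $1/L^2$ fraction of that pair, so it determines whether $(C,D)$ is flipped. Thus adjacency of $x$ and $y$ in $F$ depends only on the types of $x,C,y,D$, and the cut has rank at most $L^2$ in $F$.

So $F$ has rank-width at most $L^2$. On the other hand, the rank-width of $h$-webs tends to infinity with $h$. For subdivisions and their line graphs this follows from \cite{GW1,GW2,OS}. Complementing the set of branch vertices changes each cut rank by at most one.
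\end{proof}

\end{document}
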